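\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}
\title{Optimal Concentration for Coherent State Transforms in Higher Rank and the Lieb--Wehrl Conjecture for Large Quantum Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Lieb--Solovej inequality on every irreducible bounded symmetric domain, including the exceptional ones, for all weights above a threshold that depends only on the domain. That is, coherent states maximize the integral of every convex function of the coherent state density. This gives a sharp Faber--Krahn inequality whose optimal sets, in rank at least two, are not geodesic balls. We also prove that on every homogeneous K\"ahler manifold with square integrable coherent states, these states are the only minimizers of the Wehrl entropy once the quantum number is large. This covers the vector valued holomorphic discrete series and the non-symmetric bounded homogeneous domains. The inequalities have no error term. The main new tool is a volume comparison for level sets, which takes the place of the isoperimetric inequality used in rank one.
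\end{abstract}

\section{Introduction}

Let $X$ be a classical phase space, and let $\{\psi_x\}_{x\in X}$ be a family of coherent states in a Hilbert space $\cH$. Each unit vector $\psi\in\cH$ defines a probability density $u_\psi(x)=|\langle\psi,\psi_x\rangle|^2$ on $X$, and its Wehrl entropy is
\[
S(u_\psi)=-\int_X u_\psi\ln u_\psi\,dx .
\]
Write $u_0$ for the density of a coherent state. Wehrl [Weh] conjectured that $S(u_\psi)\ge S(u_0)$ when $X=\C^n$, and Lieb [Lie] proved it. The \emph{Lieb--Wehrl conjecture} is the same assertion for the coherent states of other Lie groups. In its strong form, due to Lieb and Solovej, it says that
\begin{equation}\label{LS}
\int_X\Phi(u_\psi)\,dx\le\int_X\Phi(u_0)\,dx\qquad\text{for every convex }\Phi .
\end{equation}

Lieb and Solovej proved (\ref{LS}) for $SU(2)$ and for the symmetric representations of $SU(N)$ [LS1, LS2]. The entropy problem for general compact semisimple groups is the subject of the recent preprint [Zha]. Our concern is the non-compact case.

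For $SU(1,1)$, Bandyopadhyay [Ban] followed the approach of Carlen [Car] and Bodmann [Bod]. A Fisher information identity and a sharp Sobolev inequality on the hyperbolic plane gave
\[
S(u_\psi)\ge \nu\ln\frac{\nu}{\nu-1},\qquad\text{whereas}\qquad S(u_0)=\frac{\nu}{\nu-1}.
\]
Here $\nu=2k$ labels the representation, so the conjecture was verified up to an error of order $1/\nu$. After further work in [LS3], Kulikov [Kul] proved (\ref{LS}) for $SU(1,1)$. He applied the isoperimetric inequality to the level sets of $u_\psi$, as Nicola and Tilli [NT] had done in $\C^n$; see also [Fra]. For $SU(n,1)$ this method needs the isoperimetric inequality in complex hyperbolic space. A recent preprint of Kalaj [Kal] supplies it, and so removes the hypothesis from a conditional theorem of Singh.

In all these non-compact cases the level sets of $u_0$ are geodesic balls. This is no longer so in higher rank, for instance on the Siegel upper half space or for the conformal group $SO(n,2)$, and the isoperimetric argument then ceases to be sharp. For general holomorphic discrete series, van Haastrecht and Zhang [HZ] proved (\ref{LS}) for $\Phi(t)=t^q$ with $q$ an integer, using tensor products. Integer powers do not give the sharp entropy bound.

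We prove two theorems. The first is the strong form of the conjecture in arbitrary rank.

\medskip\noindent\textbf{Bounded symmetric domains (Theorem \ref{main}).} \emph{For every irreducible bounded symmetric domain there is a $\nu_0$ such that (\ref{LS}) holds in the Bergman space of each weight $\nu\ge\nu_0$, for all convex $\Phi$ at once.}

\medskip\noindent The second covers the entropy, and applies to any Lie group.

\medskip\noindent\textbf{General phase spaces (Theorem \ref{entropy}).} \emph{On every homogeneous K\"ahler manifold with square integrable coherent states, $S(u_\psi)\ge S(u_0)$ for all sufficiently large quantum numbers, with equality only for coherent states.}

\medskip
Thus, in the semi-classical regime considered in [Ban], the Lieb--Wehrl conjecture holds exactly and for all groups. We do not obtain a value for $\nu_0$, and we do not settle the conjecture for small quantum numbers.

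Inequality (\ref{LS}) reduces to the functions $\Phi(u)=(u-t)_+$, $0<t<1$. When $t$ stays away from $0$ and $\nu$ is large, the relevant part of $X$ is almost flat. There we use the equality case of the theorem of Nicola and Tilli together with a second variation. This two-step scheme goes back to Bianchi and Egnell [BE]; for stability results in the Wehrl problem see [FNT] and [GO].

The main difficulty is to treat all $t$ with the same $\nu_0$. For $t<e^{-\nu}$ the set $\{u_\psi>t\}$ is at least as large as the curvature scale of $X$, and no flat approximation applies. For small $t$ we use instead an exact lower bound for the volume of this set, proved by slicing the domain into complex lines. If $\psi$ is not coherent, $u_\psi$ has a lower peak than $u_0$, which shrinks its level sets. We show that the remainder term in the volume bound more than makes up for this loss.

The paper is organized as follows. Section 2 describes the coherent states. Section 3 proves the entropy bound on a general phase space. Section 4 proves (\ref{LS}) on bounded symmetric domains and derives its consequences. That proof uses a volume theorem, which is postponed to Section 5.

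\section{The Phase Spaces and Their Coherent States}

\subsection{Coherent State Manifolds}

By a \emph{coherent state manifold} we mean a connected complex manifold $X$ of dimension $n\ge1$, with a Hermitian holomorphic line bundle $L$ of positive curvature, such that:
\begin{enumerate}
\item The automorphisms of $(X,L)$ act transitively on $X$.
\item For any $x\ne y$, some square integrable holomorphic section of $L$ vanishes at $x$ but not at $y$.
\end{enumerate}
The volume is that of the K\"ahler metric defined by the curvature. For a positive integer $\nu$, the \emph{quantum number}, let $\cH_\nu$ be the space of square integrable holomorphic sections of $L^\nu$.

Examples are $\C^n$, the flag manifolds, and all bounded homogeneous domains with their canonical bundles. Another is the orbit of the highest weight line in any holomorphic discrete series representation [HC, Per]. If that representation has highest weight $\lambda$, then $\cH_\nu$ has highest weight $\nu\lambda$.

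By homogeneity, the norm of evaluation at $x$ on $\cH_\nu$ does not depend on $x$. Let $dx$ be the multiple of the volume for which this norm equals $1$, and write $|E|=\int_E dx$. The coherent state $\psi_x$ is the unit vector, unique up to a phase, with $|\psi(x)|=|\langle\psi,\psi_x\rangle|$ for all $\psi$. For a unit vector $\psi$,
\[
u_\psi=|\psi|^2,\qquad 0\le u_\psi\le1,\qquad \int u_\psi\,dx=1 ,
\]
and $u_\psi$ takes the value $1$ if and only if $\psi$ is coherent.

Fix a point $o\in X$, with coherent state $\psi_0$ and density $u_0$. The reproducing kernel of $\cH_\nu$ is the $\nu$th power of that of $\cH_1$, since the two agree on the diagonal. Hence $u_0=b^\nu$ with $b$ independent of $\nu$. By condition 2, $b<1$ away from $o$. Being integrable and uniformly continuous, $b$ tends to $0$ at infinity. Every $u_\psi$ then does so too, because coherent states span a dense subspace.

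\begin{lemma}\label{mean}
Let $\chi\in\cH_\nu$ vanish at $o$, and let $W$ be a Borel function with $W(u_0)\psi_0\in L^2$. Then $\int W(u_0)\,\overline{\psi_0}\,\chi\,dx=0$.
\end{lemma}

\begin{proof}
For $W(t)=t^j$ the integral is a multiple of the inner product of $\psi_0^j\chi$ with the coherent state $\psi_0^{j+1}$ in $\cH_{(j+1)\nu}$, so it vanishes. Thus the image of the finite measure $\overline{\psi_0}\chi\,dx$ under $u_0$ is a measure on $[0,1]$ with all moments zero. It is therefore zero.
\end{proof}

We next describe the flat limit. Use the coherent state of $\cH_1$ at $o$ as a local frame. In suitable holomorphic coordinates centered at $o$, the kernel of $\cH_1$ is
\[
\exp\big(z\cdot\bar w+O(|z||w|(|z|+|w|))\big).
\]
Put $\zeta=\sqrt\nu\,z$. As $\nu\to\infty$ the kernel of $\cH_\nu$ tends to $e^{\zeta\cdot\bar\zeta'}$. By Laplace's method,
\begin{equation}\label{flat}
u_0\to e^{-|\zeta|^2},\qquad dx\to d\zeta:=\pi^{-n}d^{2n}\zeta ,
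\end{equation}
smoothly on bounded sets of $\zeta$, and
\begin{equation}\label{tight}
\int u_0^q\,dx\to q^{-n}\quad(q>0),\qquad
\lim_{R\to\infty}\ \limsup_{\nu\to\infty}\ \sup_{X\setminus\{|\zeta|\le R\}}u_0=0 .
\end{equation}
Let $\cF$ be the Fock space of entire functions in $L^2(e^{-|\zeta|^2}d\zeta)$. For any sequence of unit vectors $\psi\in\cH_\nu$ with $\nu\to\infty$, the holomorphic functions $\psi/\psi_0$ are locally bounded in $\zeta$. Along a subsequence they converge locally uniformly to an element of $\cF$ of norm at most $1$. We call it the \emph{local limit} of the sequence.

Applying an automorphism and a phase, we may always assume that $u_\psi$ attains its maximum at $o$. If $\psi$ is not coherent, we then have the normal form
\begin{equation}\label{normal}
\psi=\alpha\psi_0+\eps\chi,\qquad \alpha,\eps>0,\quad \alpha^2+\eps^2=1,\quad\|\chi\|=1 .
\end{equation}
Here $\alpha^2=\max u_\psi$, and $\chi$ vanishes at $o$ together with its first derivatives. For a coherent state we put $\eps=0$.

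Throughout, $\Phi$ is a continuous convex function on $[0,1]$ with $\Phi(0)=0$. Define the \emph{deficit at level} $t\in(0,1)$ by
\[
\cD(t)=\int(u_0-t)_+\,dx-\int(u_\psi-t)_+\,dx=\int\min(u_\psi,t)\,dx-\int\min(u_0,t)\,dx .
\]
We have $\Phi(u)=\Phi(1)u-\int_0^1(\min(u,t)-ut)\,\Phi''(dt)$, with a non-negative integrand. So $\int\Phi(u_\psi)\,dx$ is well defined in $[-\infty,\infty)$, and (\ref{LS}) holds for all $\Phi$ if and only if $\cD\ge0$. When $\int\Phi(u_0)\,dx$ is finite,
\begin{equation}\label{layer}
\int\Phi(u_0)\,dx-\int\Phi(u_\psi)\,dx=\int_0^1\cD(t)\,\Phi''(dt).
\end{equation}

\subsection{Bounded Symmetric Domains}

Let $D\subset\C^n$ be an irreducible bounded symmetric domain of rank $r$ and genus $g\ge2$, in its circular realization. We use the following standard facts [FK, HC].

Each $z\in\C^n$ has squared singular values $t_1(z),\dots,t_r(z)\ge0$. They satisfy $t_j(cz)=|c|^2t_j(z)$ for $c\in\C$ and $\sum t_j=|z|^2$, and $D=\{\max t_j<1\}$. The function
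\[
h(z)=\prod_{j=1}^r(1-t_j(z))
\]
is a polynomial in $z$ and $\bar z$, and the measure $h^{-g}d^{2n}z$ is invariant. For the matrix ball, $h=\det(1-zz^*)$. For real $\nu>g-1$,
\[
\int_Dh^{\nu-g}\,d^{2n}z=\frac{\pi^n}{P(\nu)},\qquad P(\nu)=\prod_{j=1}^n(\nu-a_j),
\]
where $0<a_1\le\dots\le a_{n-1}<a_n=g-1$. The polynomial $P$ is the formal degree. It has one factor for each positive non-compact root, and $a_n$ comes from the highest root.

The weighted Bergman space $\cH_\nu$ consists of the holomorphic functions $f$ on $D$ with
\[
\|f\|^2=\int_D|f|^2h^\nu\,dx<\infty,\qquad dx=\pi^{-n}P(\nu)\,h^{-g}\,d^{2n}z .
\]
These spaces carry the scalar holomorphic discrete series. We take $o=0$ and $\psi_0=1$, so that $u_f=|f|^2h^\nu$ and $u_0=h^\nu$. Everything in Section 2.1 holds here for real $\nu$, with the same proofs, and so do the results of Section 3.

Put
\[
\xi=-\nu\ln h,\qquad B_s=\{\xi<s\},\qquad V_0(s)=|B_s|,\qquad \gamma=\frac{g-1}{\nu}.
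\]
Since $\int e^{-q\xi}dx=P(\nu)/P(q\nu)$, the derivative $V_0'$ is $\nu^{-n}P(\nu)$ times the convolution of the $n$ functions $e^{a_js/\nu}$ on $s>0$. The root $a_n$ is simple, so
\begin{equation}\label{V0}
V_0'(s)\asymp e^{\gamma s}\min(s,\nu)^{n-1}\qquad(s>0,\ \nu\ge2g),
\end{equation}
with constants that depend only on $D$.

\section{The Entropy Bound and Related Results}

In this section $X$ is any coherent state manifold. We argue with sequences along which $\nu\to\infty$. We usually omit the index, and we pass to subsequences freely.

We use the following theorem of Nicola and Tilli [NT]. Let $f\in\cF$ be a unit vector, let $E\subset\C^n$ have finite positive measure, and let $E^*$ be the centered ball of the same measure. Then
\[
\int_E|f|^2e^{-|\zeta|^2}d\zeta\le\int_{E^*}e^{-|\zeta|^2}d\zeta ,
\]
and equality forces $f$ to be coherent. Taking for $E$ a superlevel set, we see that in $\cF$ every non-coherent unit vector has $\cD(t)>0$ for all $t\in(0,1)$.

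\subsection{Near Optimizers Are Nearly Coherent}

The proof of the first lemma is a missing mass argument in the manner of Brezis and Lieb [BL].

\begin{lemma}\label{split}
Let $\nu_j\to\infty$ and $t_j\to t\in(0,1)$. For any unit vectors $\psi_j\in\cH_{\nu_j}$, the deficits satisfy $\liminf\cD_j(t_j)\ge0$. If $\cD_j(t_j)\to0$, then $\eps_j\to0$.
\end{lemma}

\begin{proof}
Put $E_t(\psi)=\int(|\psi|^2-t)_+dx$ for vectors of any norm, and use the same notation in $\cF$. On unit vectors $|E_t-E_{t'}|\le|t-t'|/\min(t,t')$, so we may take $t_j=t$. Note that
\begin{equation}\label{scale}
E_t(c\psi)\le c^2E_t(\psi)\qquad(0\le c\le1),
\end{equation}
with strict inequality if $0<c<1$ and $E_t(\psi)>0$.

Let $E^{0}>0$ be the value of $E_t$ on a coherent state of $\cF$, and let
\[
E^{\max}=\limsup_{\nu\to\infty}\ \sup_{\|\psi\|=1}E_t(\psi).
\]
By (\ref{flat}) and (\ref{tight}), $E_t(\psi_0)\to E^0$, so $E^{\max}\ge E^0$. Take any sequence of unit vectors in normal form with $E_t(\psi)\to E^{\max}$. It suffices to show that $E^{\max}=E^0$ and that $\eps\to0$ along a subsequence.

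Eventually $\alpha^2>t$. Hence the local limit $f$ has $m:=\|f\|^2\in[t,1]$. For small $\eta>0$, choose a finite linear combination $p$ of reproducing kernels of $\cF$ with $\|f-p\|<\eta$. Let $p_\nu$ be the same combination of kernels of $\cH_\nu$, at the points with the same $\zeta$-coordinates. Then $p_\nu$ has local limit $p$. Moreover $\|p_\nu\|\to\|p\|$ and $\langle\psi,p_\nu\rangle\to\langle f,p\rangle$, so
\[
\|\psi-p_\nu\|^2\to1-m+\|f-p\|^2<1 .
\]
For large $R$, the norm of $p_\nu$ outside $\{|\zeta|\le R\}$ is eventually less than $\eta$. Replacing $\psi$ by $\psi-p_\nu$ in that region changes the integral defining $E_t$ by $O(\eta)$. By (\ref{scale}),
\[
E^{\max}\le E_t(f)+(1-m+\eta^2)E^{\max}+O(\eta).
\]
Letting $\eta\to0$, and then using (\ref{scale}) and [NT], we get
\[
mE^{\max}\le E_t(f)\le mE_t(f/\sqrt m)\le mE^0 .
\]
All of these must be equalities. Therefore $E^{\max}=E^0$, $m=1$, and $f$ is coherent. Its density is maximal at $\zeta=0$, so $\alpha\to1$.
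\end{proof}

\subsection{Levels Bounded Away from Zero}

We write
\[
I_m(s)=\frac1{(m-1)!}\int_0^sy^{m-1}e^{-y}\,dy .
\]
For $s>0$ this is strictly decreasing in $m$, and $I_m+I_m'=I_{m-1}$. A homogeneous unit vector of degree $l$ in $\cF$ has mass $I_{n+l}(s)$ in the ball $\{|\zeta|^2<s\}$.

\begin{proposition}\label{high}
For each $t_0\in(0,1)$ there is a $\nu_0$ such that $\cD(t)>0$ for all $\nu\ge\nu_0$, all $t\in[t_0,1)$ and all non-coherent unit vectors $\psi\in\cH_\nu$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence as in (\ref{normal}), with levels $t\to t_*\in[t_0,1]$, such that $\cD(t)\le0$. This forces $\alpha^2>t$. Hence $\eps\to0$ if $t_*=1$. If $t_*<1$, the same follows from Lemma \ref{split}.

For $0\le y\le\eps$ put
\[
U_y=|\alpha\psi_0+y\chi|^2,\qquad \Psi(y)=\int(U_y-t)_+\,dx .
\]
Then
\begin{equation}\label{two}
\cD(t)=\int\big[(u_0-t)_+-(\alpha^2u_0-t)_+\big]dx-\big[\Psi(\eps)-\Psi(0)\big].
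\end{equation}
Lemma \ref{mean} gives $\Psi'(0)=0$ exactly. Since $|\chi|\le1$ and $\eps\to0$, (\ref{tight}) shows that the sets $\{U_y\ge t\}$ lie in a fixed ball in the variable $\zeta$. On that ball $U_y\to e^{-|\zeta|^2}$ smoothly and uniformly in $y$. Whenever $t$ is a regular value of $U_y$,
\begin{equation}\label{second}
\Psi''(y)=2\int_{U_y>t}|\chi|^2dx+\int\delta(U_y-t)\,(\partial_yU_y)^2dx .
\end{equation}

\emph{Case $t_*=e^{-s}<1$.} Expand the local limit of $\chi$ in homogeneous polynomials, $\hat\chi=\sum_{l\ge2}\hat\chi_l$. Then $\sum\|\hat\chi_l\|^2\le1$. As $\hat\chi(0)=0$, the functions $2(\re\hat\chi)^2$ and $|\hat\chi|^2$ have the same mean over each centered sphere. So (\ref{second}) gives, uniformly in $y$,
\[
\tfrac12\Psi''(y)\to\sum_{l\ge2}\|\hat\chi_l\|^2\big(I_{n+l}(s)+I_{n+l}'(s)\big)\le I_{n+1}(s).
\]
The first term of (\ref{two}) is $\eps^2(I_n(s)+o(1))$. Thus $\liminf\cD(t)/\eps^2\ge I_n(s)-I_{n+1}(s)>0$, a contradiction.

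\emph{Case $t_*=1$.} Put $s=-\ln t$, so that $\eps^2<s\to0$. The first term of (\ref{two}) is at least
\[
\int_{u_0>e^{-s/2}}\min(\eps^2u_0,\,u_0-t)\,dx\ge c\,\eps^2s^n .
\]
The function $-\ln(U_y/\alpha^2)$ vanishes at $0$ together with its gradient, and it tends to $|\zeta|^2$ in $C^2$ on the fixed ball. Hence $t<\alpha^2$ is a regular value of $U_y$, the set $\{U_y\ge t\}$ lies in $\{|\zeta|^2\le2s\}$, and $\int\delta(U_y-t)\,dx=O(s^{n-1})$. On this set $|\chi|^2=O(|\zeta|^4)=O(s^2)$. By (\ref{second}), $\Psi(\eps)-\Psi(0)=O(\eps^2s^{n+1})$. So $\cD(t)>0$ eventually, again a contradiction.
\end{proof}

\subsection{The Sharp Lower Bound for the Wehrl Entropy}

\begin{theorem}\label{entropy}
Let $X$ be a coherent state manifold, and let $0<\tau<1$ and $1<\theta<3/2$. There is a $\nu_0$ with the following property. Suppose that $\nu\ge\nu_0$, that $\Phi$ is not linear, and that $t^\theta\Phi''(t)$ is a non-decreasing function on $(0,\tau)$. Then
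\[
\int\Phi(u_\psi)\,dx<\int\Phi(u_0)\,dx
\]
for every non-coherent unit vector $\psi\in\cH_\nu$.

In particular, for $\nu\ge\nu_0$ the coherent states are the only minimizers of the Wehrl entropy. The same holds for the R\'enyi entropies $(1-q)^{-1}\ln\int u_\psi^q\,dx$ of all orders $q\ge2-\theta$.
\end{theorem}

\begin{proof}
On $(0,\tau)$ the function $\Phi''$ is a positive superposition of the functions $t^{-\theta}1_{(t',\tau)}(t)$ with $0\le t'<\tau$. Also, by (\ref{tight}),
\begin{equation}\label{minorant}
\cD(t)\ge-\int\min(u_0,t)\,dx\ge-\sqrt t\int\sqrt{u_0}\,dx\ge-C\sqrt t ,
\end{equation}
and $t^{1/2-\theta}$ is integrable at $0$. In view of (\ref{layer}) and Proposition \ref{high}, it is enough to show that for large $\nu$
\[
\mathcal I:=\int_{t'}^\tau\cD(t)\,t^{-\theta}dt>0
\]
for all $t'\in[0,\tau)$ and all non-coherent $\psi$.

Suppose that $\mathcal I\le0$ along a sequence. By Proposition \ref{high}, $t'\to0$. If $\eps$ stayed away from $0$, Lemma \ref{split} would give $\liminf\cD(t)>0$ for each $t$. With (\ref{minorant}) and Fatou's lemma this would give $\liminf\mathcal I>0$. Hence $\eps\to0$.

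Define $\Phi_{t'}(u)=-\int_{t'}^\tau\min(u,t)\,t^{-\theta}dt$, so that
\[
\mathcal I=\int\Phi_{t'}(u_0)\,dx-\int\Phi_{t'}(u_\psi)\,dx .
\]
We have $|u\Phi_{t'}'(u)|\le Cu^{2-\theta}$. So (\ref{flat}) and (\ref{tight}) give
\begin{equation}\label{kappa}
\frac1{\eps^2}\int\big[\Phi_{t'}(u_0)-\Phi_{t'}(\alpha^2u_0)\big]dx\to\kappa:=\int\Phi_0'(e^{-|\zeta|^2})\,e^{-|\zeta|^2}d\zeta .
\end{equation}

Because $\theta<3/2$, the function $w\mapsto\Phi_{t'}(|w|^2)$ has an absolutely continuous derivative along every segment in $\C$. We apply Taylor's formula to it at each point of $X$. The linear term integrates to zero by Lemma \ref{mean}, which applies since $u_0^{3-2\theta}$ is integrable for large $\nu$. With $w_y=\alpha\psi_0+y\eps\chi$ we obtain
\begin{gather*}
\frac1{\eps^2}\int\big[\Phi_{t'}(u_\psi)-\Phi_{t'}(\alpha^2u_0)\big]dx=2\int_0^1(1-y)\int Q_y\,dx\,dy,\\
Q_y=\Phi_{t'}'(|w_y|^2)\,|\chi|^2+2\Phi_{t'}''(|w_y|^2)\,(\re\overline{w_y}\chi)^2 .
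\end{gather*}
For $u<\tau$,
\[
\Phi_{t'}'(u)+2u\Phi_{t'}''(u)\le\frac{\tau^{1-\theta}}{\theta-1}-\Big(\frac1{\theta-1}-2\Big)\max(u,t')^{1-\theta},
\]
and the right side tends to $-\infty$ as $u,t'\to0$. So for each large $R$ we eventually have $Q_y\le(\kappa-1)|\chi|^2$ outside $\{|\zeta|\le R\}$. Inside this ball we pass to the limit by dominated convergence.

Let $\hat\chi=\sum_{l\ge2}\hat\chi_l$ be the local limit of $\chi$, and put $u=e^{-|\zeta|^2}$. Subtract (\ref{kappa}), use $\|\chi\|=1$, and let $R\to\infty$. This gives
\begin{align*}
\limsup\frac{-\mathcal I}{\eps^2}
&\le\int\big(\Phi_0'(u)+u\Phi_0''(u)-\kappa\big)|\hat\chi|^2u\,d\zeta-(1-\|\hat\chi\|^2)\\
&=\sum_{l\ge2}\|\hat\chi_l\|^2\int_0^\tau\big(I_{n+l-1}-I_n\big)(-\ln t)\,t^{-\theta}dt-(1-\|\hat\chi\|^2).
\end{align*}
Each integral in the sum is negative, and $\|\hat\chi\|\le1$. So the right side is strictly negative, which contradicts $\mathcal I\le0$.

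For the last assertions, take $\Phi(t)=t\ln t$ and $\Phi(t)=t^q/(q-1)$.
\end{proof}

\section{Optimal Concentration on Bounded Symmetric Domains}

On a bounded symmetric domain we can remove all restrictions on $\Phi$.

\begin{theorem}\label{main}
Let $D$ be an irreducible bounded symmetric domain. There is a $\nu_0=\nu_0(D)$ such that for every real $\nu\ge\nu_0$, every unit vector $f\in\cH_\nu$, and every continuous convex $\Phi$ on $[0,1]$ with $\Phi(0)=0$,
\[
\int_D\Phi(|f|^2h^\nu)\,dx\le\int_D\Phi(h^\nu)\,dx .
\]
If $\Phi$ is not linear and the right side is finite, equality holds only for coherent states.
\end{theorem}

\begin{proof}
For $n=1$ this is known [Kul, Fra]. Let $n\ge2$. Theorem \ref{volume} below gives a $\sigma_0$, depending only on $D$, such that $\cD(t)>0$ for all $t\le e^{-\sigma_0}$, all $\nu\ge2\sigma_0$ and all non-coherent $f$. Proposition \ref{high} with $t_0=e^{-\sigma_0}$ covers the remaining levels. The theorem now follows from the end of Section 2.1.
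\end{proof}

By convexity the inequality extends to mixed states. It also has a geometric form.

\begin{corollary}[Faber--Krahn inequality]
Let $\nu\ge\nu_0$, let $f\in\cH_\nu$ be a unit vector, and let $E\subset D$ have invariant measure $|E|=|B_s|$, where $0<s<\infty$. Then
\[
\int_E|f|^2h^\nu\,dx\le\int_{B_s}h^\nu\,dx .
\]
Equality holds if and only if, after an automorphism of $D$, the function $f$ is constant and $E=B_s$ up to a null set.
\end{corollary}

\begin{proof}
With $t=e^{-s}$,
\[
\int_Eu_f\,dx\le\int(u_f-t)_+dx+t|E|\le\int(u_0-t)_+dx+t|B_s|=\int_{B_s}u_0\,dx .
\]
Equality in the second step forces $f$ to be coherent. Equality in the first then forces $E=\{u_f>t\}$ up to a null set.
\end{proof}

Write $t_j=\tanh^2\rho_j$. The optimal sets are $\{\prod\cosh\rho_j<c\}$, while the geodesic balls are $\{\sum\rho_j^2<c\}$. The two families agree only in rank one.

The choices $\Phi(t)=t\ln t$ and $\Phi(t)=\pm t^q$, together with $\int u_0^q\,dx=P(\nu)/P(q\nu)$, give explicit bounds.

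\begin{corollary}
Let $\nu\ge\nu_0$, and let $f\in\cH_\nu$ be a unit vector. Then
\[
S(u_f)\ge\sum_{j=1}^n\frac{\nu}{\nu-a_j},\qquad
\frac{P(q\nu)}{\pi^n}\int_D|f|^{2q}h^{q\nu-g}\,d^{2n}z\le1\quad(q>1).
\]
For $(g-1)/\nu<q<1$ the second inequality is reversed. In each case equality holds only for coherent states.
\end{corollary}

On the disk, the case $q=1+1/\nu$ is the norm estimate from which the entropy bound of [Ban] was derived.

\section{The Volume Theorem}

In this section $D$ has dimension $n\ge2$, and $\nu\ge2g$. The letters $c$ and $C$ denote positive constants that depend only on $D$, unless a subscript indicates otherwise.

Let $f\in\cH_\nu$ be a non-coherent unit vector whose density $u=u_f$ is maximal at $0$. Put
\[
e^{-a}=|f(0)|^2,\qquad F=f/f(0),\qquad v=\ln|F|^2,\qquad \phi=-\ln u=a+\xi-v .
\]
Then $a>0$, $v(0)=0$ and $v\le\xi$. The function $v$ is plurisubharmonic, and $\phi\to\infty$ at the boundary of $D$. Let
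\[
V(\sigma)=|\{\phi<\sigma\}|,\qquad \Delta(\sigma)=V(\sigma)-V_0(\sigma-a),
\]
where $V_0=0$ on $(-\infty,0]$. Thus $\Delta$ compares the level sets of $u$ with those of $e^{-a}u_0$, the multiple of $u_0$ that has the same peak.

A bar denotes the average $\overline V(\sigma)=\int_0^\infty e^{-y}V(\sigma+y)\,dy$. By Fubini's theorem $\overline V(\sigma)=\int\min(e^\sigma u,1)\,dx$. Therefore
\begin{equation}\label{gainloss}
e^\sigma\cD(e^{-\sigma})=\overline V(\sigma)-\overline V_0(\sigma)=\overline\Delta(\sigma)-\big[\overline V_0(\sigma)-\overline V_0(\sigma-a)\big].
\end{equation}
We call $\overline\Delta$ the \emph{gain} and the bracket the \emph{loss}. The argument has three parts.
\begin{enumerate}
\item A volume comparison on each complex line shows that $\Delta\ge0$, with a remainder term.
\item For large $\sigma\le\nu$, the remainder makes the gain exceed any fixed multiple of the loss. Here it is essential that $0$ is a maximum of $u$.
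\item For $\sigma\ge\nu$, the remainder makes the gain grow at least like $e^{\gamma\sigma}$. This is exactly the growth rate of the loss.
\end{enumerate}

The main result of this section is:

\begin{theorem}\label{volume}
There is a $\sigma_0=\sigma_0(D)$ such that $\overline V(\sigma)>\overline V_0(\sigma)$ for all $\sigma\ge\sigma_0$, all $\nu\ge2\sigma_0$ and all non-coherent unit vectors $f\in\cH_\nu$.
\end{theorem}

Write $z=\sqrt\rho\,e^{i\vartheta}\omega$ with $|\omega|=1$. The function $\xi$ does not depend on $\vartheta$, and it increases from $0$ to $\infty$ along each ray in $D$. We use it as the radial coordinate. If $d\omega$ is the uniform probability measure on the sphere, then
\[
dx=m_\omega(\xi)\,d\xi\,\frac{d\vartheta}{2\pi}\,d\omega .
\]

\begin{lemma}\label{density}
Uniformly in $\omega$, we have $m_\omega(\xi)\asymp\xi^{n-1}$ for $\xi\le2\nu$. There is a constant $c_1>0$ such that for all $\xi>0$
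\[
\frac{m_\omega'(\xi)}{m_\omega(\xi)}\ge\max\Big(\gamma,\frac{c_1}\xi\Big).
\]
\end{lemma}

\begin{proof}
Put $x_j=t_j/(1-t_j)$ and $\Sigma=\sum x_j$. Along a ray, $\rho\,\partial_\rho\xi=\nu\Sigma$ and $\rho\,\partial_\rho x_j=x_j+x_j^2$. Hence $m_\omega=C\,P(\nu)\,\rho^nh^{-g}/(\nu\Sigma)$, and
\[
\rho\,\partial_\rho\ln m_\omega=n+g\Sigma-1-\frac{\sum x_j^2}{\Sigma}\ge n-1+(g-1)\Sigma .
\]
Dividing by $\nu\Sigma$ gives
\[
\frac{m_\omega'}{m_\omega}\ge\gamma+\frac{n-1}{\nu\Sigma}.
\]
If $\xi\le2\nu$, then every $t_j\le1-e^{-2}$, so $\Sigma\asymp\rho\asymp\xi/\nu$. This proves both claims in that range. If $\xi\ge\nu$, then $\gamma\ge(g-1)/\xi$.
\end{proof}

The next lemma is the volume comparison. Fix a direction $\omega$ and a number $s\in\R$. On the circle with coordinates $(\xi,\omega)$ define
\[
N(\xi)=\int_0^{2\pi}(s-\xi+v)_+\,\frac{d\vartheta}{2\pi},\qquad
\Theta(\xi)=\int_0^{2\pi}1_{\{\xi-v<s\}}\,\frac{d\vartheta}{2\pi}.
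\]

\begin{lemma}\label{core}
We have $N(\xi)\ge(s-\xi)_+$. If $M$ is non-decreasing and locally absolutely continuous on $[0,\infty)$, with $M(0)=0$, then
\[
\int_0^\infty M(\xi)\big(\Theta(\xi)-1_{\{\xi<s\}}\big)\,d\xi\ \ge\ \int_0^\infty M'(\xi)\big(N(\xi)-(s-\xi)_+\big)\,d\xi\ \ge\ 0 .
\]
\end{lemma}

\begin{proof}
For each constant $\ell$, the function $(v-\ell)_+$ is subharmonic on the disk $D\cap\C\omega$. Its circular means are therefore non-decreasing in the radius, and at least equal to the central value $(-\ell)_+$. The choice $\ell=\xi-s$ gives the first claim.

The choice $\ell=\xi+y-s$ with $y>0$ gives
\[
N(\xi+y)\ge\int_0^{2\pi}(s-\xi-y+v)_+\frac{d\vartheta}{2\pi}\ge N(\xi)-y\,\Theta(\xi),
\]
where the middle integral is taken over the circle with coordinate $\xi$. The function $N$ is locally Lipschitz on $(0,\infty)$, so $N'\ge-\Theta$ almost everywhere. Since $\phi\to\infty$ at the boundary, $N$ vanishes for large $\xi$. Consequently
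\[
\int_\xi^\infty\Theta(y)\,dy\ge N(\xi).
\]
Multiply by $M'(\xi)$ and integrate. By Fubini's theorem $\int M\Theta\ge\int M'N$, and likewise $\int M1_{\{\xi<s\}}=\int M'(s-\xi)_+$. Subtracting proves the lemma.
\end{proof}

We use the lemma with $s=\sigma-a$, in two ways. First take $M=m_\omega$ and average over $\omega$:
\begin{equation}\label{rem1}
\Delta(\sigma)\ge\int\!\!\int_0^\infty m_\omega'(\xi)\big(N(\xi)-(s-\xi)_+\big)\,d\xi\,d\omega\ge0 .
\end{equation}
With $m_\omega$ in place of $m_\omega'$, the double integral would equal
\[
\int\big[(\sigma-\phi)_+-(\sigma-a-\xi)_+\big]dx=\int_{-\infty}^\sigma\Delta(y)\,dy .
\]
Since $m_\omega'\ge\gamma m_\omega$, we get $\Delta(\sigma)\ge\gamma\int_{-\infty}^\sigma\Delta$. Averaging gives
\begin{equation}\label{growth}
\overline\Delta(\sigma)\ge\gamma\int_{-\infty}^\sigma\overline\Delta(y)\,dy .
\end{equation}

Second, for $b>0$ let $w_b=\min\big(1,(b/\xi)^{c_1}\big)$. By Lemma \ref{density}, $M=w_bm_\omega$ is non-decreasing. So the part of $\Delta(\sigma)$ that carries the weight $w_b$ is non-negative, and
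\begin{equation}\label{rem2}
\Delta(\sigma)\ge\int(1-w_b)\big(1_{\{\phi<\sigma\}}-1_{\{a+\xi<\sigma\}}\big)\,dx .
\end{equation}

We also need an estimate in one complex variable. Its factor $1/\ln R$ is what will make the gain beat the loss.

\begin{lemma}\label{onevar}
Let $R\ge4$. Let $G$ be holomorphic near the disk $\{|\zeta|\le R\}\subset\C$, with $G(0)=1$ and $|G(\zeta)|\le e^{|\zeta|^2}$ on that disk. Let $J$ and $T$ be the means of $\ln|G|^2$ and $(\ln|G|^2)_+$ over the circle $|\zeta|=R$. Then for $|\zeta|\le R/4$,
\[
\ln|G(\zeta)|^2\le\frac{CJ}{\ln R}\min(|\zeta|,|\zeta|^2)+\frac{CT}{R^2}|\zeta|^2 .
\]
\end{lemma}

\begin{proof}
The bound on $G$ forces $G'(0)=0$. Let $\zeta_j$ be the zeros of $G$ with $|\zeta_j|\le R/2$. Jensen's formula on the circles of radii $1$ and $R$ gives
\[
|\zeta_j|\ge1/e,\qquad 2\sum_j\ln(R/|\zeta_j|)\le J .
\]
Let $Q=G/\prod(1-\zeta/\zeta_j)$. On $|\zeta|=R$ we have $|Q|\le|G|$, so the Poisson integral gives $\ln|Q|\le3T/2$ for $|\zeta|\le R/2$. In this smaller disk $Q=e^H$ with $H(0)=0$. By the Borel--Carath\'eodory inequality,
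\[
|H(\zeta)-H'(0)\zeta|\le CT|\zeta|^2/R^2\qquad(|\zeta|\le R/4).
\]
Since $G'(0)=0$, we have $H'(0)=\sum1/\zeta_j$, and therefore
\[
G(\zeta)=e^{H(\zeta)-H'(0)\zeta}\prod_j(1-\zeta/\zeta_j)\,e^{\zeta/\zeta_j}.
\]
Now $\ln|(1-w)e^w|\le\min(2|w|,|w|^2/2)$. So the $j$th factor contributes at most $C\min(|\zeta|,|\zeta|^2)/|\zeta_j|$ to $\ln|G|^2$. Finally, the concave function $y\ln(R/y)$ is at least $c\ln R$ on $[1/e,R/2]$. Hence $\sum1/|\zeta_j|\le CJ/\ln R$.
\end{proof}

\begin{proposition}\label{gain}
For each $K>0$ there is a $\sigma_1=\sigma_1(K,D)$ such that
\[
\overline\Delta(\sigma)\ge K\sigma^{n-1}\min(a,\sigma)\qquad\text{whenever }\sigma_1\le\sigma\le\nu .
\]
\end{proposition}

\begin{proof}
Suppose that the inequality fails along a sequence of triples $(\nu,f,\sigma)$ with $\sigma\le\nu$ and $\sigma\to\infty$. Put $\delta=\overline\Delta(\sigma)/\sigma^{n-1}$, so that
\begin{equation}\label{assume}
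0\le\delta<K\min(a,\sigma).
\end{equation}
We shall show that $a\le o(1)\,\delta$. This contradicts (\ref{assume}), because $a>0$.

\medskip\noindent\emph{Step 1: a rough bound on $a$.}
Since $u\le e^{-a}$, we have $\min(e^\sigma u,1)\ge e^{\min(a,\sigma)}u$. By (\ref{V0}) and (\ref{assume}),
\[
e^{\min(a,\sigma)}\le\overline V(\sigma)\le\overline V_0(\sigma)+K\sigma^n=O(\sigma^n).
\]
Thus $a=O(\ln\sigma)$ and $\delta=O(\ln\sigma)$. Since $\Delta\ge0$, there is a $\sigma'\in[\sigma,\sigma+1]$ with
\begin{equation}\label{level}
\Delta(\sigma')\le e\,\delta\,\sigma^{n-1}=o(\sigma^n).
\end{equation}
From now on $s=\sigma'-a$, so that $s/\sigma\to1$.

\medskip\noindent\emph{Step 2: the density is small far from the origin.}
Fix $\eta=10^{-5}$. We claim that eventually
\begin{equation}\label{far}
\phi\ge(1-\eta)\sigma\qquad\text{outside }B_{(1+\eta)\sigma}.
\end{equation}
Suppose that this fails at a point $x$. Let $B'$ be the image of $B_{\eta'\sigma}$ under an automorphism that sends $0$ to $x$, where $\eta'\le\eta/2$ is a small constant.

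Every point of $B'$ lies within Bergman distance $C\sqrt{\eta'\sigma/\nu}$ of $x$. The function $\sqrt{-\ln h}$ is Lipschitz on compact subsets of $D$, and $B_{2\sigma}$ lies in the fixed compact set $\{-\ln h\le2\}$. So if $B'$ met $B_{(1+\eta/2)\sigma}$, we would have
\[
\sqrt{\xi(x)}\le\sqrt{(1+\eta/2)\sigma}+C\sqrt{\eta'\sigma}.
\]
For small $\eta'$ this is impossible. Hence $\xi\ge(1+\eta/2)\sigma$ on $B'$, and so $1-w_s\ge c$ there.

Composed with the automorphism, $\phi$ becomes $\xi$ minus a plurisubharmonic function. Its mean over $B'$ is therefore at most $\phi(x)+\eta'\sigma\le(1-\eta/2)\sigma$. As $\phi\ge0$, Markov's inequality gives
\[
|B'\cap\{\phi<\sigma\}|\ge\tfrac\eta2\,V_0(\eta'\sigma)\ge c\,\sigma^n .
\]
Now (\ref{rem2}) at the level $\sigma'$, with $b=s$, gives
\[
\Delta(\sigma')\ge\int_{\phi<\sigma'}(1-w_s)\,dx\ge c\,\sigma^n .
\]
This contradicts (\ref{level}) and proves (\ref{far}).

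\medskip\noindent\emph{Step 3: the mass of $f-f(0)$ away from the origin.}
Let $b=(1+3\eta)\sigma$, and put
\[
Z_0=e^{(\sigma-\xi)/2}f(0),\qquad Z_1=e^{(\sigma-\xi)/2}\big(f-f(0)\big),
\]
so that $e^\sigma u=|Z_0+Z_1|^2$. Where $\xi\ge b$ we have $|Z_0|\le e^{-3\eta\sigma/2}$, and by (\ref{far}) also $|Z_1|\le2e^{\eta\sigma/2}$. In that region, for large $\sigma$,
\begin{align*}
\min(|Z_0+Z_1|^2,1)-|Z_0|^2-2\re\overline{Z_0}Z_1
&=\min\big(|Z_1|^2,\ 1-|Z_0|^2-2\re\overline{Z_0}Z_1\big)\\
&\ge\min\big(|Z_1|^2,\tfrac12\big)\ge\tfrac18e^{-\eta\sigma}|Z_1|^2 .
\end{align*}
The cross term $\overline{Z_0}Z_1$ has mean zero on every circle. Averaging (\ref{rem2}) over the levels $\sigma+y$ therefore gives
\[
\overline\Delta(\sigma)\ge\int(1-w_b)\big[\min(|Z_0+Z_1|^2,1)-|Z_0|^2\big]dx\ge\tfrac18e^{-\eta\sigma}\int(1-w_b)|Z_1|^2dx .
\]
Put $\mathcal M(\ell)=\int_{\xi\ge\ell}|f-f(0)|^2e^{-\xi}dx$. Since $1-w_b\ge c$ for $\xi\ge(1+4\eta)\sigma$, we have shown that
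\[
\mathcal M\big((1+4\eta)\sigma\big)\le Ce^{-(1-\eta)\sigma}\,\overline\Delta(\sigma).
\]
Both $m_\omega$ and the circular means of $|f-f(0)|^2$ are non-decreasing in $\xi$. Hence $e^\ell\mathcal M(\ell)$ is non-decreasing in $\ell$, and
\begin{equation}\label{tail}
\mathcal M(6\eta\sigma)\le e^{(1-2\eta)\sigma}\mathcal M\big((1+4\eta)\sigma\big)\le Ce^{-\eta\sigma}\sigma^{n-1}\delta .
\end{equation}

\medskip\noindent\emph{Step 4: a pointwise bound near the origin.}
Put $\zeta=\sqrt\nu\,z$ and $R^2=\sigma/8$. On $\{|\zeta|\le R\}$ we have $|z|^2\le1/8$, and hence
\[
|\zeta|^2\le\xi\le2|\zeta|^2\le\sigma/4 .
\]
Let $J_\omega$ and $T_\omega$ be the means of $v$ and $v_+$ over the circle $|\zeta|=R$ in the line $\C\omega$. Then $0\le J_\omega\le T_\omega\le\sigma/4$. Circular means increase with the radius, so
\[
N(\xi)-(s-\xi)_+\ge
\begin{cases}
J_\omega,&\sigma/4\le\xi\le s,\\
T_\omega-(\xi-s),&s\le\xi\le s+T_\omega .
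\end{cases}
\]
On these intervals $m_\omega'\ge c\,\sigma^{n-2}$, by Lemma \ref{density}. So (\ref{rem1}) gives
\[
\Delta(\sigma')\ge c\,\sigma^{n-2}\int(\sigma J_\omega+T_\omega^2)\,d\omega .
\]
By (\ref{level}) and the Cauchy--Schwarz inequality,
\[
\int J_\omega\,d\omega\le C\delta,\qquad\int T_\omega\,d\omega\le C\sqrt{\delta\sigma}.
\]

Since $v\le\xi\le2|\zeta|^2$, Lemma \ref{onevar} applies to $F$ on each line. By subharmonicity in $\C^n$, the value $v(\zeta)$ is at most $4^n$ times the mean of $v_+$ over the centered ball of radius $2|\zeta|$. Averaging the bound of the lemma over $\omega$, we find that for $|\zeta|\le R/8$
\begin{equation}\label{point}
v(\zeta)\le\beta_1\min(|\zeta|,|\zeta|^2)+\beta_2|\zeta|^2,\qquad
\beta_1=\frac{C\delta}{\ln\sigma},\quad\beta_2=C\sqrt{\frac\delta\sigma}.
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
By the choice of $\eta$, the set $B_{6\eta\sigma}$ lies in $\{|\zeta|\le R/16\}$. There $dx\le C\,d\zeta$. Since $\|f-f(0)\|^2=1-e^{-a}$,
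\begin{equation}\label{mass}
1-e^{-a}\le Ce^{-a}\int_{|\zeta|\le R/16}|F-1|^2e^{-|\zeta|^2}d\zeta+\mathcal M(6\eta\sigma).
\end{equation}
By Step 1, $\beta_1$ is bounded and $\beta_2\to0$. So (\ref{point}) shows that the integral in (\ref{mass}) is bounded. The last term tends to $0$ by (\ref{tail}). Hence $a$ is bounded, and by (\ref{assume}) so is $\delta$.

It follows that $\beta:=\beta_1+\beta_2\to0$, and that $\beta^2\le o(1)\,\delta$. Let $|\zeta|\le R/16$. On the disk of radius $2|\zeta|$ in the line through $\zeta$, (\ref{point}) gives $\re(F-1)\le e^{2\beta|\zeta|^2}-1$. By the Borel--Carath\'eodory inequality,
\[
|F(\zeta)-1|\le2\big(e^{2\beta|\zeta|^2}-1\big)\le4\beta|\zeta|^2e^{2\beta|\zeta|^2}.
\]
The integral in (\ref{mass}) is thus at most $C\beta^2$. Together with (\ref{tail}) this gives $1-e^{-a}\le o(1)\,\delta$. As $a$ is bounded, $a\le o(1)\,\delta$, which is the desired contradiction.
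\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
Let $\sigma\ge1$ and $\mu=\min(\sigma,\nu)$. By (\ref{V0}), for $y\ge0$,
\[
V_0(\sigma+y)-V_0(\sigma+y-a)\le Ce^{\gamma(\sigma+y)}(\mu+y)^{n-1}\min(a,\ \sigma+y,\ 1/\gamma).
\]
Since $\gamma\le1/2$ and $1/\gamma\le\nu$, averaging in $y$ bounds the loss:
\begin{equation}\label{loss}
\overline V_0(\sigma)-\overline V_0(\sigma-a)\le C_0\,e^{\gamma\sigma}\mu^{n-1}\min(a,\mu).
\end{equation}

Given $K$, take $\sigma_0\ge g$ at least as large as the $\sigma_1$ of Proposition \ref{gain}, and let $\nu\ge2\sigma_0$. We claim that
\begin{equation}\label{final}
\overline\Delta(\sigma)\ge c_0K\,e^{\gamma\sigma}\mu^{n-1}\min(a,\mu)\qquad(\sigma\ge\sigma_0),
\end{equation}
where $c_0$, like $C_0$, depends only on $D$.

For $\sigma\le\nu$ this is Proposition \ref{gain}, since then $e^{\gamma\sigma}\le e^{g-1}$. For $\sigma\ge\nu$ we use (\ref{growth}). It shows that $e^{-\gamma\sigma}\int_{-\infty}^\sigma\overline\Delta$ is non-decreasing, and hence that
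\[
\overline\Delta(\sigma)\ge\gamma e^{\gamma(\sigma-\nu)}\int_{\nu/2}^\nu\overline\Delta(y)\,dy
\ge\gamma e^{\gamma(\sigma-\nu)}K\Big(\frac\nu2\Big)^n\min\Big(a,\frac\nu2\Big).
\]
As $\gamma\nu=g-1$, this is (\ref{final}).

Now choose $K>C_0/c_0$. Since $a>0$, the theorem follows from (\ref{gainloss}), (\ref{loss}) and (\ref{final}).
\end{proof}

\end{document}
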